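\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{kor}[sat]{Corollary}
\newtheorem{prop}[sat]{Proposition}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{remark}
\newtheorem*{bem}{Remark}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BP}{\mathbb P}
\newcommand{\BE}{\mathbb E}
\newcommand{\CE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Limits of graphs with small separators]{A sharp recurrence test for distributional limits of graphs with small separators}
\author{Claude}
\date{Autonomous unpublished manuscript}

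\begin{abstract}
Benjamini and Schramm proved that distributional limits of finite planar graphs of bounded degree are recurrent. We determine which strongly sublinear bounds on separators, or on spectral gaps, can replace planarity. Suppose that all subgraphs with $n$ vertices have separators of size $O(f(n))$, or that they have spectral gap $O(f(n)/n)$. Either condition forces recurrence if and only if $\sum 1/(nf(n))$ diverges. In particular, square root separators do not suffice. We prove the corresponding test for $p$-parabolicity, and we show that the largest spectral dimension of a limit of graphs with separators of size $O(n^{1-1/d})$ is $d+1$.
\end{abstract}

\maketitle

\section{Introduction}
For a finite graph $H$ with $|H|$ vertices, let $\cut(H)$ be the least number of vertices whose removal leaves only components with at most $|H|/2$ vertices, and let $\lambda(H)$ be the second smallest eigenvalue of the combinatorial Laplacian of $H$. By a {\em gauge} we mean a non-decreasing function $f:[1,\infty)\to[1,\infty)$ with $f(n)=O(n^\alpha)$ for some $\alpha<1$.

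All sequences $(G_i)$ in this paper consist of finite connected graphs of uniformly bounded degree with $|G_i|\to\infty$. We say that $(G_i)$ has {\em $f$-small separators}, respectively {\em $f$-small gaps}, if there is a constant $A$ such that
$$\cut(H)\le Af(|H|),\qquad\hbox{respectively}\qquad \lambda(H)\le A\frac{f(|H|)}{|H|},$$
for all $i$ and all induced subgraphs $H\subset G_i$ with $|H|\ge2$. Choose a root $o_i$ uniformly among the vertices of $G_i$. A random rooted graph $(G,o)$ is the {\em distributional limit} of $(G_i)$ if for every $r$ the ball of radius $r$ about $o_i$ converges in law to the ball of radius $r$ about $o$.

\begin{sat}\label{main}
For every gauge $f$ the following are equivalent:
\begin{enumerate}
\item $\sum_{n\ge1}\frac1{nf(n)}=\infty$.
\item Every distributional limit of a sequence with $f$-small gaps is almost surely recurrent.
\item Every distributional limit of a sequence with $f$-small separators is almost surely recurrent.
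\end{enumerate}
\end{sat}

The model for Theorem \ref{main} is the theorem of Benjamini and Schramm \cite{BS} that limits of planar graphs are recurrent. Lee \cite{Lee} extended it to graphs excluding a fixed minor, a result he also credits to unpublished work of Angel and Szegedy. By the eigenvalue bounds of Spielman--Teng \cite{ST} and Biswal--Lee--Rao \cite{BLR}, both theorems are instances of (2) with $f\equiv1$. The closest earlier result is the criterion in the recent preprint \cite{Crit}, which gives (2), and hence (3), for $f(n)=\log(en)$. Theorem \ref{main} allows larger gauges, such as $\log n\log\log n$, and identifies the point where the conclusion fails.

Planar graphs have separators of size $O(\sqrt n)$ by the theorem of Lipton and Tarjan \cite{LT}, and so do graphs excluding a minor. This raises the question whether square root separators alone force recurrence of the limit. We refer to Benjamini's survey \cite{Ben} for the circle of problems to which it belongs, and to \cite{BST} for Kalai's parallel question on harmonic functions. The answer is negative, even for much smaller separators:

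\begin{kor}\label{transient}
For every $\epsilon>0$ there is a sequence $(G_i)$ of graphs of degree at most $4$ whose distributional limit is transient, and such that
$$\cut(H)\le9\big(\log(e|H|)\big)^{1+\epsilon}$$
for every subgraph $H$ of every $G_i$.
\end{kor}

It is easy to find transient graphs with small separators, the binary tree being one. The difficulty in Corollary \ref{transient} is to see transience from a uniformly chosen root. We also point out that the bound $f(n)=O(n^\alpha)$ cannot simply be dropped from Theorem \ref{main}. See section \ref{sec:limits} for examples concerning both points.
\medskip

Recurrence is the case $p=2$ of $p$-parabolicity. Other exponents appear for instance in the work of Benjamini and Curien \cite{BC} on limits of sphere packings. Replacing $\lambda(H)$ by the gap $\lambda_p(H)$ for the $p$-energy, defined in section \ref{sec:cutoff}, we obtain the notion of {\em $f$-small $p$-gaps}. Theorem \ref{main} is a special case of the following result.

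\begin{sat}\label{pmain}
For every gauge $f$ and every $p\in(1,\infty)$ the following are equivalent:
\begin{enumerate}
\item $\sum_{n\ge1}n^{-1}f(n)^{-1/(p-1)}=\infty$.
\item Every distributional limit of a sequence with $f$-small $p$-gaps is almost surely $p$-parabolic.
\item Every distributional limit of a sequence with $f$-small separators is almost surely $p$-parabolic.
\end{enumerate}
\end{sat}

Polynomial bounds on separators thus do not imply parabolicity for any exponent. They do, however, limit the decay of the transition probabilities $P^t(x,y)$ of the simple random walk.

\begin{sat}\label{dimension}
Let $d>1$ be real, and set $f(n)=n^{1-1/d}$ and $b=5d+7$. If $(G,o)$ is the distributional limit of a sequence with $f$-small separators, then almost surely
$$P^{2t}(o,o)\ge t^{-\frac{d+1}2}(\log t)^{-b}\quad\hbox{for all large }t.$$
Moreover, there is such a limit for which almost surely
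$$P^{2t}(o,o)\le t^{-\frac{d+1}2}(\log t)^{b}\quad\hbox{for all large }t.$$
\end{sat}

In other words, the largest possible spectral dimension is $d+1$. For comparison, $\BZ^d$ has separators of this size and spectral dimension $d$, while cutting the graphs into pieces and waiting for the walk to leave a piece gives only the upper bound $2d$. With square root separators the spectral dimension can therefore be $3$, but not more. We have not optimized $b$.
\medskip

Here is an outline of the proof of Theorem \ref{pmain}. If the gaps are small, then every set $Q$ of vertices carries a function of energy $O(f(|Q|))$ which equals $0$ on a definite proportion of $Q$ and $1$ on another. We split $Q$ at a random value of this function and iterate. For most roots this gives a cutoff function at most dyadic scales. A typical root is far from where the energy of the large scales is spent, so the scales behave like resistors in series, and this produces the sum in (1). For the converse we thicken the canopy tree until it is transient. Thickening creates small subgraphs which are hard to separate. We make these subgraphs large by replacing each edge by a graph of great length, bounded resistance and bounded treewidth.
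\medskip

Section \ref{sec:limits} contains notation and examples. The cutoff functions are constructed in section \ref{sec:cutoff} and combined in section \ref{sec:capacity}. In section \ref{sec:canopy} we describe the thickened canopy trees, and in section \ref{sec:proof} we prove Theorem \ref{pmain}, together with Theorem \ref{main} and Corollary \ref{transient}. Sections \ref{sec:routing} and \ref{sec:dimension} are devoted to Theorem \ref{dimension}.

\section{Limits}\label{sec:limits}
In this section we fix notation and recall the little potential theory that we need. See \cite{Woess} for background.
\medskip

We identify a set of vertices with the subgraph it induces, and denote by $B(x,r)$ the closed ball in the graph metric. For a function $u$ on the vertices and an edge $e=yz$ we write
$$|\nabla u(e)|=|u(y)-u(z)|,\qquad \CE_p(u)=\sum_e|\nabla u(e)|^p.$$
If $u$ is defined only on a subgraph, the sum runs over the edges of that subgraph. The letters $c$ and $C$ denote positive constants which may change from line to line.

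\subsection{Parabolicity}
For $1<p<\infty$ set
$$\capa_p(x,r)=\inf\{\CE_p(u)\mid u(x)=1,\ u=0\hbox{ outside }B(x,r)\}.$$
This quantity is non-increasing in $r$ and depends only on $B(x,r+1)$. An infinite connected graph of bounded degree is {\em $p$-parabolic} if $\capa_p(x,r)\to0$ as $r\to\infty$ for one, equivalently every, vertex $x$. It is $2$-parabolic if and only if the simple random walk is recurrent.

\begin{lem}\label{paths}
If there is a random infinite simple path $\gamma$ starting at a vertex $x$ with $\sum_e\BP(e\in\gamma)^{p/(p-1)}<\infty$, then the graph is not $p$-parabolic.
\end{lem}
\begin{proof}
If $u$ has finite support and $u(x)=1$, then $1\le\sum_e\BP(e\in\gamma)|\nabla u(e)|$. H\"older's inequality bounds $\CE_p(u)$ from below.
\end{proof}

We will use the series in Theorem \ref{pmain} in condensed form. Comparison with $\int_0^\infty f(e^t)^{-1/(p-1)}dt$ gives:
\medskip

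\noindent{\bf Fact.} {\em For every $a>0$, the series $\sum_nn^{-1}f(n)^{-1/(p-1)}$ converges if and only if $\sum_kf(2^{ak})^{-1/(p-1)}$ does.}

\subsection{Two examples}
The {\em canopy tree} $T$ has vertices $(k,i)$, where $k,i\ge0$ are integers, and $(k,i)$ is joined to its {\em parent} $(k+1,\lfloor i/2\rfloor)$. We call $k$ the {\em level} of $(k,i)$.
\medskip

\noindent{\bf Example:} {\em The role of the root.} Let $G_i$ be the binary tree of depth $i$. All its subgraphs satisfy $\cut(H)\le1$. Rooted at the top, these trees converge to the infinite binary tree, which is transient. Their distributional limit is instead the canopy tree, which is recurrent.
\medskip

\noindent{\bf Example:} {\em Functions which are not gauges.} Let $G_i$ be connected cubic graphs with girths $g_i$ and orders $n_i$, both strictly increasing. Set $f=1$ on $[1,g_1)$ and $f=n_i$ on $[g_i,g_{i+1})$. Subgraphs of $G_i$ with fewer than $g_i$ vertices are forests, so $\cut(H)\le f(|H|)$ for all $H\subset G_i$. If each $g_{i+1}$ is large enough in terms of $n_i$, then $\sum1/(nf(n))$ diverges. The distributional limit is nevertheless the $3$-regular tree.

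\section{Gaps and cutoff functions}\label{sec:cutoff}
Fix $p\in(1,\infty)$. For a finite graph $H$ with at least two vertices set
$$\lambda_p(H)=\min_u\frac{\CE_p(u)}{\min_{a\in\BR}\sum_x|u(x)-a|^p},$$
where $u$ ranges over the non-constant functions. Then $\lambda_2(H)=\lambda(H)$, and $\lambda_p(H)=0$ if $H$ is disconnected. A sequence has {\em $f$-small $p$-gaps} if there is $A$ such that each of its members $G$ satisfies
\begin{equation}\label{gap}
\lambda_p(H)\le A\frac{f(|H|)}{|H|}\quad\hbox{for all induced }H\subset G\hbox{ with }|H|\ge2.
\end{equation}
Conditions of this kind are upper bounds on the Poincar\'e profiles of Hume, Mackay and Tessera \cite{HMT}. It is well known that they follow from bounds on separators:

\begin{lem}\label{sepgap}
If $H$ has degree at most $D$ and $|H|\ge2$, then $\lambda_p(H)\le2^{p+2}D\cut(H)/|H|$.
\end{lem}
\begin{proof}
Let $X$ realize $\cut(H)$. The components of $H-X$ and the points of $X$ partition $H$ into sets of size at most $|H|/2$. Some union $U$ of these sets satisfies $|H|/4\le|U|\le3|H|/4$. Every edge leaving $U$ meets $X$, so $\CE_p(\one_U)\le D|X|$. On the other hand, $\sum_x|\one_U(x)-a|^p\ge2^{-p}|H|/4$ for all $a$.
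\end{proof}

The next lemma is an instance of Maz'ya's truncation method \cite{Mazya}.

\begin{lem}\label{truncation}
Let $K=3\cdot4^p$ and suppose that $\lambda_p(H)\le\mu$, where $\mu>0$. Then there is $u:H\to[0,1]$ such that the sets $U=\{u=1\}$ and $W=\{u>0\}$ satisfy
$$U\ne\emptyset,\qquad|W|\le|H|/2,\qquad|W|\le K|U|,\qquad\CE_p(u)\le K\mu|U|.$$
\end{lem}
\begin{proof}
Take a function realizing $\lambda_p(H)$ and subtract a median. The energies of its positive and negative parts add up to at most its own energy. One of these parts is therefore a non-zero function $g\ge0$, supported on at most $|H|/2$ vertices, with $\CE_p(g)\le\mu\sum g^p$.

For $i\in\BZ$ let $u_i=\min\{1,\max\{0,2^{-i}g-1\}\}$. The associated sets are $U_i=\{g\ge2^{i+1}\}$ and $W_i=\{g>2^i\}$. Since $\sum_i2^i|\nabla u_i|=|\nabla g|$ on each edge, we have $\sum_i2^{ip}\CE_p(u_i)\le\CE_p(g)$. Also
$$\sum_i2^{ip}|W_i|\le2\sum g^p,\qquad\sum_i2^{ip}|U_i|\ge4^{-p}\sum g^p.$$
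Hence $\sum_i2^{ip}(\mu^{-1}\CE_p(u_i)+|W_i|)\le K\sum_i2^{ip}|U_i|$. It follows that there is $i$ with $U_i\neq\emptyset$ and $\mu^{-1}\CE_p(u_i)+|W_i|\le K|U_i|$.
\end{proof}

\begin{prop}\label{balanced}
Suppose that $G$ satisfies \eqref{gap}. For every set $Q$ of at least two vertices there is $u_Q:Q\to[0,1]$ with
$$\CE_p(u_Q)\le2KAf(|Q|)$$
which takes each of the values $0$ and $1$ at no fewer than $|Q|/(4K)$ vertices.
\end{prop}
\begin{proof}
Set $\mu=2Af(|Q|)/|Q|$ and $Q_1=Q$. Given $Q_i$, apply Lemma \ref{truncation} to it, call the result $u_i,U_i,W_i$, and set $Q_{i+1}=Q_i\setminus U_i$. Stop at the first $I$ with $\sum_{i\le I}|W_i|\ge|Q|/4$. For $i\le I$ we have $|Q_i|>3|Q|/4$. Thus $|Q_i|\ge2$ and $\lambda_p(Q_i)\le\mu$, so the lemma does apply. Define
$$u_Q(y)=\max\{u_i(y)\mid i\le I,\ y\in Q_i\}.$$
This function vanishes outside $\bigcup W_i$, a set of size at most $3|Q|/4$. It equals $1$ on the disjoint sets $U_i$, whose total size is at least $|Q|/(4K)$.

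Let $yz$ be an edge in $Q$ with $u_Q(y)>u_Q(z)$, and choose $i$ with $y\in Q_i$ and $u_i(y)=u_Q(y)$. As $u_Q(z)<1$, the vertex $z$ was never removed. So $z\in Q_i$, and $u_Q(y)-u_Q(z)\le u_i(y)-u_i(z)$. We conclude that $\CE_p(u_Q)\le\sum_i\CE_p(u_i)\le K\mu|Q|$.
\end{proof}

\section{The capacity of a random vertex}\label{sec:capacity}
We now combine the functions $u_Q$ over many scales. For $p=2$, cutoff functions are also derived from the gaps of induced subgraphs in \cite{Crit}, where they are used to bound return probabilities. We estimate capacities directly, which works for every $p$ and every gauge.

Fix $0<\alpha<\beta<1$ with $f(n)=O(n^\alpha)$ and an integer $L\ge\beta/(\beta-\alpha)$. Treating the terms with $j\le Lk$ and $j>Lk$ separately, and using $f\ge1$, we get
\begin{equation}\label{tail}
\sum_{j>k}2^{-\beta(j-k)}f(2^j)\le Cf(2^{Lk})+C\sum_{j>Lk}2^{\beta k-(\beta-\alpha)j}\le Cf(2^{Lk})
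\end{equation}
for all $k\ge0$. Set
$$S_N=\sum_{k=0}^Nf(2^{Lk})^{-1/(p-1)}.$$

\begin{prop}\label{capacity}
Suppose that the finite graph $G$ satisfies \eqref{gap}, and let $o$ be a uniformly chosen vertex. For all $N\ge0$ and $\delta,\tau>0$,
$$\BP\big(\capa_p(o,2^N)>\tau\big)\le C\delta+\frac C{\tau\delta^pS_N^{p-1}},$$
where $C$ depends only on $A,f,p,\alpha,\beta$ and $L$.
\end{prop}

\begin{proof}
Let $n=|G|$. We construct a random family of sets, called {\em cells}. The whole vertex set is a cell. If $Q$ is a cell with at least two vertices, pick $\theta_Q\in(0,1)$ uniformly and independently of all earlier choices, and declare $\{u_Q<\theta_Q\}$ and $\{u_Q>\theta_Q\}$ to be cells. Almost surely these two sets partition $Q$. By Proposition \ref{balanced} each has at most $(1-\frac1{4K})|Q|$ vertices.

The cells containing a vertex $x$ form a chain whose sizes decrease at least geometrically. Let $Q_k(x)$ be the largest of them with at most $2^k$ vertices. Notice that $y\in Q_k(x)$ if and only if $x\in Q_k(y)$.

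Each vertex lies in a bounded number of cells with $2^{j-1}<|Q|\le2^j$, so there are at most $C2^{-j}n$ such cells. For an edge $e$, let $b_j(e)$ be the maximum of $|\nabla u_Q(e)|$ over those of them which contain both endpoints of $e$, and $0$ if there are none. Then
\begin{equation}\label{bj}
\sum_eb_j(e)^p\le C2^{-j}f(2^j)\,n.
\end{equation}

Set $\epsilon=(1-\beta)/p$. We say that the scale $k$ is {\em good} for $x$ if
$$|u_Q(x)-\theta_Q|\ge\delta\,(2^k/|Q|)^\epsilon\quad\hbox{for every cell }Q\ni x\hbox{ with }|Q|>2^k.$$
Conditionally on the choices which produced $Q$, this inequality fails with probability at most $2\delta(2^k/|Q|)^\epsilon$. Along any chain of cells of size greater than $2^k$, these numbers add up to at most $C\delta$. Hence
\begin{equation}\label{bad}
\BP(k\hbox{ is not good for }x)\le C\delta.
\end{equation}

\noindent{\bf Claim.} {\em If $k$ is good for $x$, then there is a function $F_{k,x}\ge0$, supported in $Q_k(x)$, with $F_{k,x}(x)=1$ and}
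$$|\nabla F_{k,x}(e)|\le\delta^{-1}\max_{j>k}2^{\epsilon(j-k)}b_j(e)\quad\hbox{\em for every edge }e.$$

For each cell $Q\ni x$ with $|Q|>2^k$ consider the function
$$g_Q(y)=\min\left\{1,\max\left\{0,\frac{u_Q(y)-\theta_Q}{u_Q(x)-\theta_Q}\right\}\right\}$$
on $Q$. It equals $1$ at $x$, and it vanishes on the one of the two parts of $Q$ which does not contain $x$. Since $k$ is good, it satisfies the gradient bound of the claim on the edges of $Q$. Let $F_{k,x}$ be the minimum of the functions $g_Q$ on $Q_k(x)$, an empty minimum being $1$, and let it be $0$ elsewhere. The bound is clear for edges with both endpoints, or no endpoint, in $Q_k(x)$. Suppose that $e=yz$ with $y\in Q_k(x)$ and $z\notin Q_k(x)$, and let $Q$ be the smallest cell containing $x$ and $z$. Then $y\in Q$, $|Q|>2^k$ and $g_Q(z)=0$. Thus $|\nabla F_{k,x}(e)|\le g_Q(y)=|\nabla g_Q(e)|$. This proves the claim.
\medskip

The numbers $a_k=f(2^{Lk})^{-1/(p-1)}/S_N$, for $0\le k\le N$, add up to $1$. Set
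$$v_x=\sum_{k\le N,\ k\text{ good for }x}a_kF_{k,x}.$$
By \eqref{bad} we have $\BE(1-v_x(x))\le C\delta$, and therefore
\begin{equation}\label{value}
\BP\big(v_x(x)<1/2\big)\le C\delta.
\end{equation}

To estimate the energy, fix an edge $e=yz$ and let the root $x$ vary. Put
$$c_k=a_k\delta^{-1}\max_{j>k}2^{\epsilon(j-k)}b_j(e),\qquad Y_k=Q_k(y)\cup Q_k(z).$$
The claim gives $|\nabla v_x(e)|\le\sum_kc_k\one_{Y_k}(x)$. The sets $Y_k$ increase with $k$, and $|Y_k|\le2^{k+1}$. Grouping the vertices $x$ according to the first $Y_i$ containing them, and using Young's convolution inequality, we find
\begin{align*}
\sum_x|\nabla v_x(e)|^p&\le\sum_i2^{i+1}\Big(\sum_{k\ge i}c_k\Big)^p
=2\sum_i\Big(\sum_{k\ge i}2^{-\frac{k-i}p}\,2^{\frac kp}c_k\Big)^p\\
&\le C\sum_k2^kc_k^p\le C\delta^{-p}\sum_ka_k^p\,2^k\sum_{j>k}2^{p\epsilon(j-k)}b_j(e)^p.
\end{align*}
Now sum over $e$. By \eqref{bj} and \eqref{tail},
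\begin{align*}
\frac1n\sum_x\CE_p(v_x)&\le C\delta^{-p}\sum_{k\le N}a_k^p\sum_{j>k}2^{-\beta(j-k)}f(2^j)\\
&\le C\delta^{-p}\sum_{k\le N}a_k^pf(2^{Lk})=C\delta^{-p}S_N^{1-p}.
\end{align*}

The function $v_x$ is supported in $Q_N(x)$. Setting it to zero outside the component of $x$ in $Q_N(x)$ does not increase its energy, and that component lies in $B(x,2^N)$. Hence $\capa_p(x,2^N)\le2^p\CE_p(v_x)$ whenever $v_x(x)\ge1/2$. The proposition follows from \eqref{value} and Markov's inequality.
\end{proof}

\section{Thickened canopy trees}\label{sec:canopy}
In this section we construct the graphs which show that our results are sharp. Modifications of the canopy tree are a familiar source of transient distributional limits \cite{GN,Lee,PR}, and the skeleton below is a variant of the horocyclic products used by Angel and Hutchcroft \cite{AH}. Replacing edges by long graphs of bounded resistance occurs, for a different purpose, in an example of Hutchcroft and Nachmias described in \cite[Section 6.1]{CFG}. What we need from the combination is control of the separators of all subgraphs.

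\subsection{Spindles}
Call a sequence $(m_k)_{k\ge0}$ {\em admissible} if $m_0=1$ and $m_{k+1}\in\{m_k,2m_k\}$ for all $k$. If $x_0=1$ and $x_k\le x_{k+1}\le2x_k$, then rounding each $x_k$ down to a power of $2$ gives an admissible sequence.

Fix $\nu\ge1$. Rounding $x_i=\min_{0\le j\le i}2^{i-j}(j+1)^\nu$ in this way, we obtain an admissible sequence $(w_i)$ with
\begin{equation}\label{widths}
c(i+1)^\nu\le w_i\le(i+1)^\nu.
\end{equation}
For an integer $\ell\ge1$, consider the rooted tree of depth $\ell$ which has $w_i$ edges between depths $i$ and $i+1$, and in which vertices of equal depth have equally many children. The {\em spindle of length $\ell$} is obtained by gluing this tree to its mirror image along the leaves. The two roots are its {\em poles}. They have degree $1$ and are at distance $2\ell$. The other vertices, called {\em interior}, have degree at most $3$, and there are at most $2\ell^{\nu+1}$ of them.

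A spindle has a tree decomposition in which every bag has at most $4$ vertices and some bag contains both poles. Indeed, take for each edge of the rooted tree the bag formed by its endpoints and their mirror images, and join it to the bag of the preceding edge.

\subsection{The graph $\Gamma$}
Let $(m_k)$ be admissible and let $(\ell_k)$ be a non-decreasing sequence of positive integers with
\begin{equation}\label{volume}
\sum_k2^{-k}m_k\ell_k^{\nu+1}<\infty.
\end{equation}
The {\em fiber} over a vertex $t$ of level $k$ of the canopy tree $T$ is the set $\{t\}\times\BZ/m_k\BZ$. If $t'$ is the parent of $t$, join $(t,r)$ to $(t',r')$ whenever $r'\equiv r\pmod{m_k}$. We call the resulting graph the {\em skeleton}. It has $m_{k+1}$ edges between the fibers over $t$ and $t'$. Replace each of them by a spindle of length $\ell_k$, which we say has {\em level} $k$. The result is an infinite graph $\Gamma$ of degree at most $4$. Every automorphism of $T$ induces an automorphism of $\Gamma$.

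Let $\Gamma_N$ be the finite subgraph formed by the fibers over $(N,0)$ and its descendants, together with the spindles between them. Every vertex of $\Gamma_N$ is connected to the top fiber, and every vertex of the top fiber is connected to the single vertex over $(0,0)$. So $\Gamma_N$ and $\Gamma$ are connected.

\begin{lem}\label{limit}
We have $2^N\le|\Gamma_N|\le C2^N$, and the distributional limit of $(\Gamma_N)$ is $\Gamma$ with a random root.
\end{lem}
\begin{proof}
Assign to a vertex $t\in T$ of level $k$ its fiber and the interior vertices of the spindles leading to the fiber over its parent. The number $v_k$ of these vertices satisfies $1\le v_k\le5m_k\ell_k^{\nu+1}$, and
$$|\Gamma_N|=m_N+\sum_{k<N}2^{N-k}v_k.$$
By \eqref{volume}, $2^{-N}|\Gamma_N|$ converges to $Z=\sum_k2^{-k}v_k<\infty$. A uniform vertex of $\Gamma_N$ is therefore assigned to level $k$ with probability tending to $2^{-k}v_k/Z$. For fixed $k,r$ and large $N$, the $r$-balls about such a vertex in $\Gamma_N$ and in $\Gamma$ agree. The automorphisms of $T$ act transitively on each level. Hence the limit is $\Gamma$, rooted by choosing $k$ with probability $2^{-k}v_k/Z$ and then a uniform vertex among those assigned to $(k,0)$.
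\end{proof}

\subsection{Separators}
We use the standard fact that if a finite graph $H$ has a tree decomposition with bags of size at most $s$, then $\cut(H)\le s$; see for example \cite[Section 2]{BST}.

\begin{lem}\label{separators}
For every finite subgraph $H\subset\Gamma$ and every $k\ge0$,
$$\cut(H)\le\frac{|H|}{\ell_k}+4m_k.$$
\end{lem}
\begin{proof}
Say that $H$ {\em crosses} a spindle if it contains a path in that spindle joining the poles. For a spindle of level at least $k$, such a path has at least $\ell_k$ interior vertices. So $H$ crosses at most $|H|/\ell_k$ of these spindles. Let $X$ contain one pole of each spindle of level at least $k$ which is crossed.

Form a graph $\Gamma'$ from $\Gamma$ by replacing each spindle of level at least $k$ by two copies of itself, one attached only at the lower pole and the other only at the upper pole. Since $H-X$ crosses none of these spindles, it is isomorphic to a subgraph of $\Gamma'$.

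Each component of $\Gamma'$ is a copy of $\Gamma_k$, or a single vertex, with pendant spindles attached. The skeleton of $\Gamma_k$ has a tree decomposition with bags of size at most $2m_k$: use the union of each fiber with the fiber over the parent, when there is one. Attaching the decompositions of the spindles, we obtain a tree decomposition of each component of $\Gamma'$ with bags of size at most $4m_k$. Thus $\cut(H-X)\le4m_k$, and the lemma follows.
\end{proof}

\subsection{Ascending paths}
Define the {\em height} on $\Gamma$ so that the fibers of level $k$ have height $2(\ell_0+\dots+\ell_{k-1})$ and the height within a spindle grows with the distance from its lower pole. Every edge joins consecutive heights. The {\em ascending path} from a vertex is the random path which at each step follows a uniformly chosen upward edge.

\begin{lem}\label{energy}
If $\nu=p$ and $\sum_km_k^{-1/(p-1)}<\infty$, then $\Gamma$ is not $p$-parabolic.
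\end{lem}
\begin{proof}
Let $\gamma$ be the ascending path from the vertex over $(0,0)$. By induction on $k$, it meets the fiber over $(k,0)$ in a uniform point and leaves it through a uniformly chosen one of $m_{k+1}$ spindles. Inside that spindle it uses a uniform edge between any two consecutive heights. Therefore
$$\sum_e\BP(e\in\gamma)^{\frac p{p-1}}=2\sum_km_{k+1}^{-\frac1{p-1}}\sum_{i<\ell_k}w_i^{-\frac1{p-1}}.$$
The inner sums are bounded by \eqref{widths}. Now apply Lemma \ref{paths}.
\end{proof}

\begin{lem}\label{dirichlet}
If $u:\Gamma_N\to\BR$ vanishes on the top fiber, then
$$\sum_xu(x)^2\le C\,\CE_2(u)\sum_{k<N}\frac{2^k}{m_k}\sum_{i<\ell_k}\frac1{w_i}.$$
\end{lem}
\begin{proof}
Let $E_h$ be the set of edges of $\Gamma_N$ between heights $h$ and $h+1$. Vertices of $\Gamma_N$ of equal height have equal numbers of upward edges and equal numbers of downward edges. So the ascending path from a uniform vertex of any given height $h'\le h$ uses a uniform edge of $E_h$. If $\gamma_x$ is the ascending path from $x$, stopped at the top fiber, then $\sum_x\BP(e\in\gamma_x)\le|\Gamma_N|/|E_h|$ for $e\in E_h$. By Cauchy--Schwarz,
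$$u(x)^2\le\Big(\sum_h\frac1{|E_h|}\Big)\sum_h|E_h|\sum_{e\in E_h}\BP(e\in\gamma_x)|\nabla u(e)|^2.$$
Summing over $x$ gives $\sum u^2\le|\Gamma_N|\,\CE_2(u)\sum_h|E_h|^{-1}$. The numbers $|E_h|$ are $2^{N-k}m_{k+1}w_i$, listed twice for each $k<N$ and $i<\ell_k$. Since $|\Gamma_N|\le C2^N$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{pmain}}\label{sec:proof}

\begin{named}{Theorem \ref{pmain}}
For every gauge $f$ and every $p\in(1,\infty)$ the following are equivalent:
\begin{enumerate}
\item $\sum_{n\ge1}n^{-1}f(n)^{-1/(p-1)}=\infty$.
\item Every distributional limit of a sequence with $f$-small $p$-gaps is almost surely $p$-parabolic.
\item Every distributional limit of a sequence with $f$-small separators is almost surely $p$-parabolic.
\end{enumerate}
\end{named}

\begin{proof}
Assume (1), and let $(G,o)$ be the limit of a sequence with $f$-small $p$-gaps. The event in Proposition \ref{capacity} depends only on a ball of fixed radius about the root, so the estimate holds for $(G,o)$ too. By (1) we have $S_N\to\infty$. Letting first $N\to\infty$ and then $\delta\to0$, we get
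$$\BP\Big(\lim_{r\to\infty}\capa_p(o,r)>\tau\Big)=0\quad\hbox{for every }\tau>0.$$
This is (2). By Lemma \ref{sepgap}, (2) implies (3).

Suppose now that the series in (1) converges. We show that (3) fails. Set $\nu=p$ and $a=\frac1{4(p+1)}$, and let
$$\ell_k=\lceil2^{ak}\rceil,\qquad f_k=\frac{f(2^{ak})}{f(1)},\qquad x_k=\min_{0\le j\le k}2^{(k-j)/2}f_j.$$
Then $x_0=1$ and $x_k\le x_{k+1}\le\sqrt2\,x_k$. Let $(m_k)$ be the admissible sequence obtained by rounding $(x_k)$. We have $m_k\le2^{k/2}$ and $\ell_k^{p+1}\le C2^{k/4}$, so \eqref{volume} holds. Moreover,
$$\sum_km_k^{-\frac1{p-1}}\le C\sum_k\sum_{j\le k}\big(2^{(k-j)/2}f_j\big)^{-\frac1{p-1}}\le C\sum_jf_j^{-\frac1{p-1}}<\infty.$$
By Lemmas \ref{limit} and \ref{energy}, the distributional limit of $(\Gamma_N)$ is not $p$-parabolic.

Finally, let $H\subset\Gamma$ have $n$ vertices, and choose $k\ge1$ with $2^{a(k-1)}\le n<2^{ak}$. Then $n\le\ell_k$ and $m_k\le2m_{k-1}\le2f_{k-1}\le2f(n)$. Lemma \ref{separators} yields
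\begin{equation}\label{nine}
\cut(H)\le1+8f(n)\le9f(n).
\end{equation}
So $(\Gamma_N)$ has $f$-small separators.
\end{proof}

Theorem \ref{main} is the case $p=2$. Corollary \ref{transient} follows from the construction above and \eqref{nine}, with $p=2$ and $f(n)=(\log(en))^{1+\epsilon}$.

\section{Routings and metrics}\label{sec:routing}
We turn to the lower bound in Theorem \ref{dimension}. Throughout this section $G$ is a connected graph with $n\ge2$ vertices and degree at most $D$, such that
$$\cut(H)\le A|H|^\alpha\quad\hbox{for all subgraphs }H,\qquad\hbox{where }\alpha=1-\tfrac1d\in(0,1).$$
Constants depend only on $A$, $D$ and $d$. Our goal is the following statement. Here a function $\omega>0$ on the edges is viewed as an assignment of lengths, and $\dist_\omega$ is the resulting path metric.

\begin{prop}\label{metric}
For all sufficiently large $R$ and all $\delta\in(0,1)$ there are edge lengths $\omega$ and disjoint sets of vertices $S_1,\dots,S_N$ such that:
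\begin{enumerate}
\item $\sum_e\omega(e)^2\le Cn/R^2$.
\item $|S_i|\le R^{d+1}\log R$ for all $i$, and $\sum_i|S_i|\ge(1-\delta)n$.
\item $\dist_\omega(S_i,S_j)\ge c\delta/(\log R)^2$ for $i\ne j$.
\end{enumerate}
\end{prop}

As in the work of Biswal, Lee and Rao \cite{BLR}, the lengths come by duality from a lower bound on the congestion of flows. To obtain that bound from separators we sample an expander from the flow, a device also used by Korhonen and Lokshtanov \cite{KL}.

\subsection{Congestion}
We need two standard facts.
\medskip

\noindent{\bf Fact.} {\em For every subgraph $H$ and every probability measure on its vertices, there is a set $X$ with $|X|\le C|H|^\alpha$ such that each component of $H-X$ has measure at most $1/2$.}
\medskip

To see this, cut $H$ in half, then cut the component of measure greater than $1/2$ if there is one, and so on. The total cost is at most $\sum_{j\ge0}A(2^{-j}|H|)^\alpha$. The second fact is the existence of cubic expanders \cite{Bollobas}.
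\medskip

\noindent{\bf Fact.} {\em There is $\eta\in(0,1)$ such that for every even $m\ge4$ some cubic graph on $m$ vertices cannot be split into components of size at most $m/2$ by deleting fewer than $\eta m$ edges.}
\medskip

A {\em routing} of a set $S$ of vertices assigns to each $(x,y)\in S\times S$ a probability distribution on the simple paths from $x$ to $y$ in $G$ together with one further outcome, called {\em failure}. Choose $x,y\in S$ independently and uniformly, and then sample from this distribution. Let $\phi$ be the probability of failure, and let $q(e)$ be the probability of obtaining a path through the edge $e$.

\begin{lem}\label{congestion}
Let $\kappa=\eta/36$. There is $M_0$ such that for all $R\ge1$, every routing of a set with at least $1/\kappa$ vertices satisfies
$$\phi+\frac1R\sum_eq(e)+M_0R^{d-1}\sum_eq(e)^2\ge\kappa.$$
\end{lem}
\begin{proof}
Write $W=\sum q(e)^2$. If the inequality fails, then $\phi\le\kappa$, $\sum q(e)\le R$ and $W\le1/(M_0R^{d-1})$. Let $F$ be a cubic graph as above, with $m$ to be chosen. Assign independent uniform points $x_v\in S$ to the vertices of $F$. Orient the edges of $F$. Given the points, sample independently for each edge $vv'$ an outcome from the distribution assigned to $(x_v,x_{v'})$. Call the outcome {\em proper} if it is a path with at least one edge.

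Discard an edge of $F$ if its outcome is not proper, or if its path meets the proper path of an edge disjoint from it. An outcome is improper with probability at most $\phi+1/|S|\le2\kappa$. The outcomes of two disjoint edges are independent. They are therefore intersecting proper paths with probability at most
$$\sum_z\Big(\sum_{e\ni z}q(e)\Big)^2\le2DW.$$
So the expected number of discarded edges is at most $\frac{3m}2(2\kappa+3DmW)$. Let $H$ be the union of the points $x_v$ and of all sampled paths. Then $\BE|H|\le m+\frac{3m}2R\le3mR$. By Markov's inequality, there is a choice for which at most $9\kappa m+14Dm^2W$ edges are discarded and $|H|\le9mR$.

Apply the first fact to $H$ and the empirical measure of the points $x_v$. We get a set $X$ with $|X|\le C_1(mR)^\alpha$. The remaining edges of $F$ whose paths contain a given vertex are pairwise adjacent, so there are at most three of them. Delete also those whose paths meet $X$. A component of what is left of $F$ is either a single vertex, or has all its points $x_v$ in one component of $H-X$. In both cases it has at most $m/2$ vertices. Hence
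\begin{equation}\label{expander}
\eta m\le9\kappa m+14Dm^2W+3C_1(mR)^\alpha.
\end{equation}

Let $M_1=\max\{4,(12C_1/\eta)^d\}$, let $m$ be the least even integer with $m\ge M_1R^{d-1}$, and take $M_0=112DM_1/\eta$. Since $m\le2M_1R^{d-1}$, each of the three terms on the right of \eqref{expander} is at most $\eta m/4$. This is a contradiction.
\end{proof}

\begin{lem}\label{dual}
Let $R\ge1$ and $|S|\ge1/\kappa$. There is a function $\omega_S\ge0$ on the edges of $G$ with $\sum_e\omega_S(e)^2\le4M_0R^{d-1}$ such that, for the lengths $R^{-1}+\omega_S$, every subset of $S$ of diameter at most $\kappa/4$ has at most $(1-\kappa/4)|S|$ elements.
\end{lem}
\begin{proof}
Set $M=M_0R^{d-1}$. The routings of $S$ form a compact convex set, on which $\phi$ and $q$ are affine. Choose one minimizing
$$\Psi=\phi+R^{-1}\sum q(e)+M\sum q(e)^2,$$
and put $\omega_S=2Mq$. Comparison with the routing which always fails gives $\Psi\le1$, and hence $\sum\omega_S^2\le4M$.

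By the first order condition, our routing also minimizes the affine function
$$(\phi',q')\mapsto\phi'+\sum_e\big(R^{-1}+\omega_S(e)\big)q'(e).$$
The minimum of this function is $\BE\min\{1,\dist(x,y)\}$, where the distance is taken for the lengths $R^{-1}+\omega_S$. Its value at our routing is at least $\Psi$, and $\Psi\ge\kappa$ by Lemma \ref{congestion}. A subset violating the conclusion would make this expectation at most $\kappa/4+\kappa/2<\kappa$.
\end{proof}

\subsection{Splitting into clusters}
We recall the ball growing argument of Leighton and Rao \cite{LR}.

\begin{lem}\label{carving}
Let $S$ be a metric space with at most $r$ points, let $\rho>0$, and let $J\ge1$ be an integer. There are subsets of $S$ of diameter at most $2J\rho$, at mutual distances greater than $\rho$, which cover all but at most $|S|(\log r)/J$ points.
\end{lem}
\begin{proof}
Pick a point and let $B_j$ be the closed ball of radius $j\rho$ about it. For some $0\le j<J$ we have $|B_{j+1}|\le r^{1/J}|B_j|$. Keep $B_j$, discard $B_{j+1}\setminus B_j$, and repeat in $S\setminus B_{j+1}$. The proportion of discarded points is at most $1-r^{-1/J}\le(\log r)/J$.
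\end{proof}

\begin{proof}[Proof of Proposition \ref{metric}]
Choose $r=2^k$ with $R^{2d}\le r<2R^{2d}$. Repeatedly remove a smallest separator from each component with more than $r$ vertices. The components so treated whose size lies in $(2^{j-1},2^j]$ are disjoint. The number of removed vertices is thus at most
$$\sum_{j>k}2^{1-j}n\cdot A2^{\alpha j}\le Cnr^{-1/d}\le Cn/R^2.$$
The final components and the removed points partition $G$ into sets of size at most $r$, our initial {\em clusters}. The set $E_0$ of edges between distinct clusters has size at most $Cn/R^2$.

Let $s=R^{d+1}\log R$, which we may assume is at least $1/\kappa$, and set
$$I=\lceil4\kappa^{-1}\log r\rceil,\qquad J=\lceil\delta^{-1}I\log r\rceil,\qquad\rho=\frac\kappa{8J}.$$
Notice that $c\delta/(\log R)^2\le\rho\le1$. We perform $I$ rounds. In each round, every cluster $S$ with $|S|>s$ is given the metric induced by the lengths $R^{-1}+\omega_S$ of Lemma \ref{dual}, and is replaced by the subsets provided by Lemma \ref{carving}. These subsets have diameter at most $\kappa/4$, and hence size at most $(1-\kappa/4)|S|$. Since $(1-\kappa/4)^Ir\le1$, the final clusters $S_1,\dots,S_N$ have size at most $s$. At most $In(\log r)/J\le\delta n$ vertices have been discarded. This proves (2).

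Let $\omega$ be $R^{-1}$ plus the pointwise maximum of $\one_{E_0}$ and of all the functions $\omega_S$ that were used. At most $n/s$ clusters are treated in each round, so
$$\sum_e\omega(e)^2\le C\frac n{R^2}+CI\frac nsR^{d-1}\le C\frac n{R^2}.$$
This is (1). If two final clusters come from different initial ones, then every path between them meets $E_0$, and their distance is at least $1$. Otherwise they were separated by more than $\rho$ for one of the length functions $R^{-1}+\omega_S\le\omega$. This gives (3).
\end{proof}

\section{Return probabilities and the proof of Theorem \ref{dimension}}\label{sec:dimension}
To pass from Proposition \ref{metric} to return probabilities we follow the approach of Lee \cite{Lee}, using Ball's Markov type inequality for Hilbert space \cite{Ball}. For the example we decompose functions according to the symmetries of the canopy tree; compare \cite{AW}.

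\begin{named}{Theorem \ref{dimension}}
Let $d>1$ be real, and set $f(n)=n^{1-1/d}$ and $b=5d+7$. If $(G,o)$ is the distributional limit of a sequence with $f$-small separators, then almost surely
$$P^{2t}(o,o)\ge t^{-\frac{d+1}2}(\log t)^{-b}\quad\hbox{for all large }t.$$
Moreover, there is such a limit for which almost surely
$$P^{2t}(o,o)\le t^{-\frac{d+1}2}(\log t)^{b}\quad\hbox{for all large }t.$$
\end{named}

\begin{proof}[Proof of the lower bound]
Consider first a finite graph as in section \ref{sec:routing}. For large $t$, apply Proposition \ref{metric} with
$$R=\sqrt t\,(\log t)^5,\qquad\delta=(\log t)^{-2},$$
and let $\rho=c\delta/(\log R)^2$ be the bound in (3). The functions
$$\Phi_i(x)=\max\{0,1-2\rho^{-1}\dist_\omega(x,S_i)\}$$
have disjoint supports. Hence $\Phi=(\Phi_1,\dots,\Phi_N)$ sends $S_i$ to the $i$-th basis vector of $\BR^N$, and $|\Phi(y)-\Phi(z)|^2\le8\omega(e)^2/\rho^2$ for each edge $e=yz$.

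Let $(X_t)$ be the simple random walk started from its stationary distribution, which is within a factor $D$ of the uniform one. Since $1-\mu^t\le t(1-\mu)$ for $\mu\in[-1,1]$, the spectral theorem gives
$$\BE|\Phi(X_t)-\Phi(X_0)|^2\le t\,\BE|\Phi(X_1)-\Phi(X_0)|^2\le\frac{Ct}{R^2\rho^2}\le C\delta.$$
Each of $X_0$ and $X_t$ lies outside $\bigcup S_i$ with probability at most $D\delta$. Thus $X_0$ and $X_t$ lie in a common $S_i$ with probability at least $1-C\delta$. By Markov's inequality, all but $C\delta n$ vertices $x$ belong to some $S_i$ with $\sum_{y\in S_i}P^t(x,y)\ge1/2$. For these vertices, reversibility and Cauchy--Schwarz give
\begin{equation}\label{return}
P^{2t}(x,x)\ge\frac1D\sum_{y\in S_i}P^t(x,y)^2\ge\frac1{4D|S_i|}\ge c\,t^{-\frac{d+1}2}(\log t)^{-5d-6}.
\end{equation}

The number $P^{2t}(x,x)$ depends only on $B(x,2t)$, and our constants are uniform along the sequence. In the limit, the lower bound \eqref{return} therefore fails at $o$ with probability at most $C(\log t)^{-2}$. By the Borel--Cantelli lemma, it holds almost surely for $t=2^k$ and all large $k$. As $P^{2t}(o,o)$ is non-increasing in $t$, the first assertion follows.
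\end{proof}

\begin{proof}[Proof of the upper bound]
We use the graph $\Gamma$ of section \ref{sec:canopy} with $\nu=1$. The numbers $y_k=9\cdot2^k/(k+3)^2$ satisfy $y_0=1$ and $y_k\le y_{k+1}\le2y_k$. Set $\ell_k=\lceil y_k^{1/(d+1)}\rceil$, and obtain $m_k$ by rounding $y_k^{(d-1)/(d+1)}$ down to a power of $2$. Then $m_k\ell_k^2\le4y_k$, so \eqref{volume} holds.

Given $H\subset\Gamma$ with $n$ vertices, let $k$ be least with $y_k^{d/(d+1)}\ge n$. Then $y_k^{d/(d+1)}\le2n$, and Lemma \ref{separators} gives
$$\cut(H)\le5y_k^{(d-1)/(d+1)}\le10\,n^{1-1/d}.$$
So $(\Gamma_N)$ has $f$-small separators. By Lemma \ref{limit}, it suffices to bound the return probabilities at each vertex of $\Gamma$.

Let $z$ be the vertex over $(0,0)$. We work in $\ell^2(\Gamma)$ with the vertices weighted by their degrees, so that $P$ is self-adjoint. Let $h_j$ be $2^{-j}$ times the indicator function of the $2^j$ vertices of height $0$ in $\Gamma_j$, and put $\psi_j=h_{j-1}-h_j$. Then
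$$\one_{\{z\}}=\sum_{j\ge1}\psi_j,\qquad\|\psi_j\|^2=2^{-j}\deg(z).$$
Let $\sigma_j$ be the involution of $\Gamma$ induced by exchanging the two subtrees of $T$ below $(j,0)$. It commutes with $P$, sends $\psi_j$ to $-\psi_j$, and fixes $\psi_i$ for $i>j$. The functions $P^t\psi_j$ are therefore pairwise orthogonal, and
\begin{equation}\label{orthogonal}
\deg(z)\,P^{2t}(z,z)=\sum_{j\ge1}\|P^t\psi_j\|^2.
\end{equation}

The space of functions $u$ with $u\circ\sigma_j=-u$ is invariant under $P$. Such a function vanishes outside $\Gamma_j$ and on the top fiber of $\Gamma_j$. By \eqref{widths} we have $\sum_{i<\ell_k}w_i^{-1}\le C(k+1)$, and $2^k/m_k\le C(k+1)^22^{2k/(d+1)}$. Lemma \ref{dirichlet}, applied to $|u|$, yields
$$\|u\|^2\le Cj^32^{\frac{2j}{d+1}}\,\CE_2(|u|).$$
Consequently
$$|\langle Pu,u\rangle|\le\langle P|u|,|u|\rangle=\|u\|^2-\CE_2(|u|)\le\big(1-cj^{-3}2^{-\frac{2j}{d+1}}\big)\|u\|^2.$$
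This bounds the norm of $P$ on that space, and \eqref{orthogonal} gives
$$P^{2t}(z,z)\le\sum_{j\ge1}2^{-j}\exp\big(-c\,t\,j^{-3}2^{-\frac{2j}{d+1}}\big).$$
Let $J$ be the largest integer with $2^{2J/(d+1)}\le t/(\log t)^5$. The terms with $j\le J$ contribute at most $\exp(-c(\log t)^2)$, and the others at most $2^{-J}$. Hence
$$P^{2t}(z,z)\le C\,t^{-\frac{d+1}2}(\log t)^{\frac{5(d+1)}2}$$
for large $t$. If $x$ is at distance $r$ from $z$, then $P^{2t}(x,x)\le4^{2r}P^{2t+2r}(z,z)$. The same bound thus holds at $x$, with a constant depending on $x$. Since $5(d+1)/2<b$, this completes the proof of Theorem \ref{dimension}.
\end{proof}

\end{document}
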